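\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Pleijel's theorem for singular sub-Laplacians]{Singular sub-Laplacians: contractions, Dirichlet spectra, and Pleijel's theorem}
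\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Pleijel's nodal domain theorem for every sub-Laplacian given by real analytic H\"ormander vector fields on a closed manifold of dimension at least two, and for every smooth sub-Laplacian on a closed surface. Nothing is assumed about the singular set. The constant depends only on the number of vector fields and on the step, and it has to tend to one as the step grows. The main tool is the convergence of Dirichlet heat kernels of arbitrary open sets under contractions to homogeneous spaces of a nilpotent group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s.intro}

Consider the Dirichlet Laplacian on a bounded domain in $\R^n$, $n\geqslant2$, with eigenvalues $\lambda_1\leqslant\lambda_2\leqslant\cdots$. Let $\nu_k$ be the largest number of nodal domains of an eigenfunction for $\lambda_k$. On the variational side, the restrictions of an eigenfunction to its nodal domains are test functions, and this leads to Courant's bound $\nu_k\leqslant k$. On the geometric side, the Faber--Krahn inequality bounds the volume of a nodal domain from below, while Weyl's law counts eigenvalues by volume. Comparing the two constants, Pleijel \cite{Pl} and B\'erard and Meyer \cite{BM} obtained
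\begin{equation}\label{e.Pleijel}
\limsup_{k\to\infty}\frac{\nu_k}{k}<1 .
\end{equation}

Now let $L=\sum_{j=1}^mX_j^*X_j$, where the vector fields $X_j$ satisfy H\"ormander's condition on a closed manifold of dimension $n\geqslant2$. Eswarathasan and Letrouit \cite{EL} proved Courant's bound for $L$ in two cases: when the data are real analytic, and when $n=2$. In \cite[Section 1.5.1]{EL} they posed the problem of extending \eqref{e.Pleijel} to sub-Laplacians.

For equiregular structures, Frank and Helffer \cite{FH1} reduced this problem to an inequality on Carnot groups. They verified it for all but four products of a Heisenberg group with a Euclidean space, and Qiu \cite{Qiu} verified it for all but four $H$-type groups. By \cite{FH1}, the Heisenberg case also follows from Pansu's conjecture, for which see the preprints \cite{CKL}. Beyond the equiregular case, \cite{FH2} treats a class of operators of Baouendi--Grushin type by comparison with the Euclidean constants away from the degeneracy.

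All these proofs count every nodal domain by its volume. For a general singular structure this meets a basic obstacle. Most eigenfunctions may concentrate on the singular set \cite{CHT2}, where the tangent spaces are not groups and no suitable Faber--Krahn inequality is known.

Our goal is to solve the problem in both cases in which \cite{EL} establishes Courant's bound. We show in Theorem~\ref{t.main} that if the $X_j$ are real analytic, or if $n=2$, then
\begin{equation}\label{e.main}
\limsup_{k\to\infty}\frac{\nu_k}{k}\leqslant\gamma(m,s)<1,
\end{equation}
where $s$ is the step. This includes analytic structures of Grushin and Martinet type of every order, and structures whose singular set is not a manifold. For non-analytic vector fields in dimension $n\geqslant3$ we do not obtain \eqref{e.main}. There we prove only that $\nu_k\leqslant\gamma k$, with $\gamma<1$, for a positive proportion of all $k$.

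The starting point is the approach of Carfagnini, Gordina and Teplyaev \cite{CGT} to small deviations. They use heat kernel bounds and the Dynkin--Hunt formula to handle the Dirichlet spectrum of an open set with arbitrary boundary. They then carry this spectrum along a contraction, in their case from $\operatorname{SU}(2)$ to the Heisenberg group, to a space with dilations. We apply this to contractions with moving base points. We show that at the scale of one wavelength a definite share of the manifold, measured by the heat trace, is close to a Carnot group. In that part there are more Dirichlet eigenvalues than nodal domains. In the remaining part we do not count nodal domains at all, and use only the min-max principle.

Section~\ref{s.prelim} fixes the setting and proves a Faber--Krahn inequality on Carnot groups. Section~\ref{s.contractions} deals with contractions and Dirichlet heat kernels. In Section~\ref{s.dilations} we use dilations to find many points at which the structure is close to a Carnot group, and in Section~\ref{s.deficiency} we turn these points into a bound on the nodal count. The main results are proved in Section~\ref{s.main}. Section~\ref{s.example} shows that $\gamma$ has to depend on $s$.

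\section{Preliminaries and general results}\label{s.prelim}

\subsection{Setting and basic assumptions}

\begin{assumption}\label{a.system}
$M$ is a closed connected manifold of dimension $n\geqslant2$ with a smooth positive density $\mu$. The vector fields $X_1,\dots,X_m$ are smooth, and their brackets of length at most $s$ span every tangent space.
\end{assumption}

We call $(M,\mu,X)$ a \emph{system}. It is \emph{analytic} if $M$ and the $X_j$ are real analytic. Let $|Xf|^2=\sum_j(X_jf)^2$, and let $L\geqslant0$ be the operator of the Dirichlet form $\Ecal(f)=\int|Xf|^2d\mu$. We write $d$ for the Carnot--Carath\'eodory distance, $B(x,r)$ for its balls, and $N(\lambda)$ for the number of eigenvalues of $L$ in $[0,\lambda]$.

\begin{notation}
The numbers $n,m,s$ are fixed. Unless stated otherwise, constants and exponents depend only on them. The phrase \emph{for small $h$} allows a threshold that depends on the system and on all parameters chosen earlier.
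\end{notation}

The heat kernel $p_t$ of $L$ is smooth \cite{Ho}. For any open $\Omega\subset M$ the Dynkin--Hunt formula gives $0\leqslant p^\Omega_t\leqslant p_t$. Hence, as in \cite[Section 2]{CGT}, the Dirichlet spectrum of $\Omega$ is discrete and
\begin{equation}\label{e.expansion}
p_t^\Omega(x,y)=\sum_ke^{-\lambda_k^\Omega t}\varphi_k^\Omega(x)\varphi^\Omega_k(y),
\end{equation}
whatever the boundary of $\Omega$ is.

If $Lu=\lambda u$ and $D$ is a nodal domain of $u$, then $u_D=u1_D$ is Lipschitz. Testing the equation with $\chi^2u_D$ gives, for every $d$-Lipschitz function $\chi$,
\begin{equation}\label{e.nodal}
\Ecal(\chi u_D)=\lambda\|\chi u_D\|^2+\int|X\chi|^2u_D^2\,d\mu .
\end{equation}

\subsection{Model spaces}

Let $\ff$ be the free nilpotent Lie algebra of step $s$ with generators $e_1,\dots,e_m$ and dilations $\delta_t$. Fix an inner product for which the layers are orthogonal. Let $F$ be the simply connected group of $\ff$, and $Y_\eta$ the left-invariant field given by $\eta\in\ff$.

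Denote by $\Gr$ the Grassmannian of subspaces of $\ff$ of codimension $n$, each identified with its orthogonal projection. Let $\Scal\subset\Gr$ be the set of subalgebras, and $\Ccal\subset\Scal$ the set of dilation-invariant ideals. Both sets are compact and semialgebraic.

For $\kk\in\Scal$ let $E=\exp(\kk)\backslash F$, with base point $o$. The fields $Y_\eta$ project to fields $\widehat X_\eta$ on $E$. We normalize the invariant measure $\widehat\mu$ on $E$ so that the image at $o$ of the unit cube of $\kk^\perp$ has volume one. Let $p^\kk_t$ be the heat kernel of $\widehat L=-\sum_j\widehat X_{e_j}^2$, and let $\sigma^\kk$ be the measure on $[0,\infty)$ with Laplace transform $p_t^\kk(o,o)$. Then
\[
P(\kk):=p_1^\kk(o,o)=\int_\kk p_1^F(\exp\eta)\,d\eta .
\]
The heat kernel $p_1^F$ of $F$ is a positive Schwartz function \cite{FS}. So the last integral defines $P$ as a positive continuous function on all of $\Gr$.

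If $\kk\in\Ccal$, then $E$ is a Carnot group of dimension $n$. Its homogeneous dimension $Q\leqslant ns$ is locally constant on $\Ccal$. By scaling,
\begin{equation}\label{e.Weylconstant}
\sigma^\kk[0,\lambda]=W(\kk)\lambda^{Q/2},\qquad W(\kk)=\frac{P(\kk)}{\Gamma(Q/2+1)} .
\end{equation}
We fix an extension of $W$ from $\Ccal$ to a positive continuous function on $\Gr$.

\subsection{A Faber--Krahn inequality on Carnot groups}

For a function $f\geqslant0$ on a nilpotent Lie group put
\[
\Acal(f)=\int\Big(\int f(y)f(yg)\,dy\Big)^2dg .
\]
The next lemma is proved in Appendix~\ref{s.appendix}.

\begin{lemma}\label{l.convolution}
On a simply connected nilpotent Lie group of dimension $n\geqslant3$,
\[
\Acal(f)\leqslant c_n\,|\{f\neq0\}|\,\|f\|_2^4,\qquad c_n=\frac{\sqrt2}{4}\Big(\frac{4}{3\sqrt3}\Big)^{n-3}.
\]
\end{lemma}

\begin{proposition}[Faber--Krahn against Weyl]\label{p.FK}
Let $\kk\in\Ccal$, and let $f\neq0$ be a function on $E$ with Rayleigh quotient at most $\lambda$. Then
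\[
W(\kk)\,\lambda^{Q/2}\,\widehat\mu\{f\neq0\}\geqslant\frac{3}{2\sqrt2}>1.0606 .
\]
\end{proposition}

\begin{proof}
If $n=2$, then $E=\R^2$, and the classical Faber--Krahn inequality gives the lower bound $j_{0,1}^2/4>1.44$.

Let $n\geqslant3$. We may assume that $\lambda=1$, $f\geqslant0$, $\|f\|_2=1$ and $\widehat\mu\{f\ne0\}<\infty$. Put $a=Q/2$ and $b=1+2/a$. As in the Berezin--Li--Yau argument \cite{LY}, we test $f$ against $(b-\widehat L)_+$. By \eqref{e.Weylconstant} and the Plancherel formula \cite{Ch}, the convolution kernel $K$ of this operator satisfies
\[
\|K\|_2^2=\int(b-\tau)_+^2\,d\sigma^\kk(\tau)=\frac{2Wb^{a+2}}{(a+1)(a+2)} .
\]
Moreover $b-1\leqslant\langle(b-\widehat L)_+f,f\rangle\leqslant\|K\|_2\,\Acal(f)^{1/2}$. Together with Lemma~\ref{l.convolution} this gives
\[
W\,\widehat\mu\{f\neq0\}\geqslant\frac1{c_nl(a)},\qquad l(a)=\frac{a+2}{2(a+1)}\Big(1+\frac2a\Big)^a .
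\]

It remains to check that $l(a)\,(4/(3\sqrt3))^{n-3}\leqslant8/3$. From $\log(1+x)\leqslant x/\sqrt{1+x}$ we get $a\log(1+2/a)\leqslant2-2/(a+2)$, and so
\[
l(a)\leqslant\frac{e^2}{2}\exp\Big(-\frac{a}{(a+1)(a+2)}\Big)<3.7 .
\]
This suffices for $n\geqslant5$. For $n=4$ we have $2\leqslant a\leqslant7/2$, so $l(a)<3.3$, which suffices too. For $n=3$ the possible values are $l(3/2)<2.5$ and $l(2)=8/3$.
\end{proof}

\section{Contractions and Dirichlet heat kernels}\label{s.contractions}

Substituting $X_j$ for $e_j$ in brackets of length at most $s$ defines a linear map $\xi\mapsto X_\xi$ from $\ff$ to vector fields. For $h>0$ and $x\in M$ put
\[
X^h_\xi=X_{\delta_h\xi},\qquad \beta_{x,h}\xi=X_\xi^h(x),\qquad \kk(x,h)=\ker\beta_{x,h}\in\Gr .
\]
Let $\Lambda(x,h)$ be the $\mu$-volume of the image under $\beta_{x,h}$ of the unit cube of $\kk(x,h)^\perp$. We have $\kk(x,th)=\delta_t^{-1}\kk(x,h)$. By the Cauchy--Binet formula,
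\begin{equation}\label{e.scaling}
t^{ns}\Lambda(x,h)\leqslant\Lambda(x,th)\leqslant t^n\Lambda(x,h),\qquad 0<t\leqslant1 .
\end{equation}

\begin{notation}
We set
\[
d\omega_h=\frac{W(\kk(x,h))}{\Lambda(x,h)}\,d\mu(x),\qquad Z_h(\rho)=\{x\in M:\dist(\kk(x,h),\Ccal)<\rho\}.
\]
\end{notation}

The function $\Lambda$ is comparable to the volume polynomial of \cite{NSW}, and $\omega_h(M)$ to the integral in the eigenvalue estimate of \cite{FP}.

\subsection{Lifting and charts}

The lifting below is a form of the one due to Rothschild and Stein \cite{RS}. The description of blow-ups by limits of $\kk(x,h)$, and the use of period bounds, come from \cite{AMY,Mo}. We include proofs because we need uniformity in the system.

\begin{lemma}\label{l.lifting}
Let $\Phi(\xi)=\exp(X^h_\xi)x$, regarded as a map from $F$ to $M$ in exponential coordinates. The following statements hold uniformly in $x$. The terms $O(h)$ are in $C^\infty$ on bounded sets of $\xi$, with constants depending on the system.

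(1) $d(\exp X_\xi^h)_x\circ\beta_{x,h}=\beta_{\Phi(\xi),h}\circ A(\xi)$, where $A(\xi)=e^{-\ad\xi}+O(h)$. In particular $\kk(\Phi(\xi),h)=A(\xi)\kk(x,h)$.

(2) There are vector fields $Y^h_\eta=Y_\eta+O(h)$, linear in $\eta$, with $d\Phi(Y_\eta^h)=X^h_\eta\circ\Phi$.

(3) For $R\geqslant1$ and small $h$ we have $B(x,Rh)\subset\Phi(\{|\xi|\leqslant CR^s\})$.

(4) For $R\geqslant1$ and small $h$, every orbit of period one of $X^h_\eta$ with $|\eta|\leqslant R$ is constant.
\end{lemma}

\begin{proof}
Brackets of length greater than $s$ are smooth combinations of shorter ones. Hence
\[
[X^h_\xi,X^h_\eta](y)=\beta_{y,h}\big([\xi,\eta]+h\,r_h(y,\xi)\eta\big),
\]
where the matrix $r_h$ is linear in $\xi$ and bounded in $C^\infty(M)$. Let $\phi_\tau$ be the flow of $X_\xi^h$, and solve
\[
A_\tau'=-\big(\ad\xi+h\,r_h(\phi_\tau x,\xi)\big)A_\tau,\qquad A_0=I .
\]
Then $(d\phi_\tau)^{-1}\beta_{\phi_\tau x,h}A_\tau$ is constant in $\tau$, which is (1).

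By variation of constants,
\[
d\Phi(\xi)=\beta_{\Phi(\xi),h}\int_0^1A_1A_\tau^{-1}d\tau=\beta_{\Phi(\xi),h}\Big(\int_0^1e^{-\tau\ad\xi}d\tau+O(h)\Big).
\]
The last integral is the Maurer--Cartan form of $F$. Inverting the matrix in parentheses gives (2). For (3), lift a horizontal curve by means of the fields $Y^h_{e_j}$ and compare it with the horizontal curve in $F$ that has the same controls.

The orbits in (4) have length $O(h)$, so they lie in a chart, where $X^h_\eta$ has Lipschitz constant $O(h)$. By \cite{Yo}, a nonconstant periodic orbit of a field with Lipschitz constant $\ell$ has period at least $2\pi/\ell$.
\end{proof}

\begin{definition}\label{d.contraction}
A \emph{contraction} to $\kk\in\Gr$ is a sequence of systems, points $x_i$ and scales $h_i$ with $\kk(x_i,h_i)\to\kk$, subject to two conditions. The terms $O(h_i)$ in Lemma~\ref{l.lifting} and the functions $(\operatorname{div}_\mu X_\eta^{h_i})\circ\Phi_i$ tend to zero in $C^\infty_{loc}$. Statement (4) of that lemma holds with radii $R_i\to\infty$.
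\end{definition}

Both conditions hold once each $h_i$ is small enough for the $i$th system. Since $\Gr$ is compact, a statement that fails for arbitrarily small $h$ in each of a sequence of systems also fails along some contraction. This is how we obtain constants that do not depend on the system.

\begin{proposition}[Charts]\label{p.charts}
The limit $\kk$ of a contraction lies in $\Scal$. Let $\psi:E\to F$ be a smooth section that maps $o$ to the identity, and put $\Psi_i=\Phi_i\circ\psi$. On each relatively compact open subset of $E$, the map $\Psi_i$ is an embedding for large $i$. Moreover, in $C^\infty_{loc}$,
\[
\Psi_i^*X^{h_i}_\eta\to\widehat X_\eta,\qquad \mu_i:=\frac{\Psi_i^*\mu}{\Lambda(x_i,h_i)}\to\widehat\mu .
\]
If $\kk\in\Ccal$, then the densities $\Psi_i^*\omega_{h_i}$ converge locally uniformly to $W(\kk)\widehat\mu$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.lifting}, the involutive distributions $\ker d\Phi_i$ converge in $C^\infty_{loc}$ to $g\mapsto\{Y_\eta(g):\eta\in\Ad_{g^{-1}}\kk\}$. This is the right-invariant distribution generated by $\kk$. It is therefore involutive, $\kk$ is a subalgebra, and the leaves are the cosets $\exp(\kk)g$.

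The section $\psi$ is transversal to the cosets, so $\Psi_i$ is eventually a local diffeomorphism. The field $\Psi_i^*X_\eta^{h_i}$ is the projection of $Y^{h_i}_\eta$ to the section along $\ker d\Phi_i$, and so it converges to $\widehat X_\eta$. Its divergences with respect to both $\mu_i$ and $\widehat\mu$ tend to zero. Thus the differential of $\log(d\mu_i/d\widehat\mu)$ tends to zero. The value of this function at $o$ tends to zero by our normalizations.

To prove injectivity, suppose that $y_i=\Psi_i(z_i)=\Psi_i(z_i')$ with $z_i\ne z_i'$, $z_i\to z$ and $z_i'\to z'$. Put $g=\psi(z)$ and $g'=\psi(z')$. By the inverse function theorem there are nonzero $\eta_i\to\log(g^{-1}g')$ such that the time one flow of $Y^{h_i}_{\eta_i}$ takes $\psi(z_i)$ to $\psi(z_i')$. By Lemma~\ref{l.lifting}(4) we have $\eta_i\in\kk(y_i,h_i)$, and these spaces converge to $\Ad_{g^{-1}}\kk$. Hence $g'\in\exp(\kk)g$, so $z=z'$. Any limit $\eta$ of $\eta_i/|\eta_i|$ now gives a nonzero vector $Y_\eta(g)$ tangent both to the section and to the coset. This is impossible.

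Finally let $\kk\in\Ccal$. Then $\kk(\Psi_iz,h_i)\to\kk$ because $\kk$ is an ideal. Also $\Lambda(\Psi_iz,h_i)/\Lambda(x_i,h_i)\to1$ because $\widehat X_\eta$ and $\widehat\mu$ are left-invariant on the group $E$.
\end{proof}

\subsection{Convergence of heat kernels}

For $x\in\Omega$ define the local spectral measure
\[
\sigma^\Omega_{x,h}(I)=\Lambda(x,h)\sum_{k:\,h^2\lambda_k^\Omega\in I}\varphi_k^\Omega(x)^2 .
\]
The next theorem is the analogue of the convergence of Dirichlet heat kernels in \cite[Section 5]{CGT}. For the hypoelliptic compactness argument, and for the case of a fixed base point, see \cite{CHT1}.

\begin{theorem}\label{t.heat}
Along a contraction to $\kk$, let $\Omega_i$ be any open sets containing $B(x_i,r_ih_i)$, where $r_i\to\infty$. Then, locally uniformly on $(0,\infty)\times E\times E$,
\begin{equation}\label{e.heat}
\Lambda(x_i,h_i)\,p^{\Omega_i}_{th_i^2}(\Psi_iz,\Psi_iz')\longrightarrow p_t^\kk(z,z').
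\end{equation}
Consequently $\sigma_{x_i,h_i}^{\Omega_i}\to\sigma^\kk$ vaguely on $[0,\infty)$.
\end{theorem}

\begin{proof}
Let $q_i$ be the left side of \eqref{e.heat}, and let $L_i$ be the pullback of $h_i^2L$. Every compact set is eventually mapped into $\Omega_i$, and the coefficients of $L_i$ converge in $C^\infty_{loc}$ to those of $\widehat L$. We have
\[
q_i\geqslant0,\qquad\int q_i\,d\mu_i(z')\leqslant1,\qquad(2\partial_t+L_{i,z}+L_{i,z'})q_i=0 .
\]
The constants in H\"ormander's local estimates \cite{Ho} depend only on finitely many derivatives of the coefficients and on a lower bound for a determinant of brackets. Hence $(q_i)$ is precompact in $C^\infty_{loc}$.

The diffusion generated by $-\widehat L$ is the projection of a left-invariant diffusion on $F$, so it does not explode. By stability of stochastic differential equations, the diffusions generated by $-L_i$ converge to it in law. In particular, the probability of leaving a large compact set before time $t$ is uniformly small. Thus $\int q_if\,d\mu_i\to\int p_t^\kk f\,d\widehat\mu$ for $f\in C_c(E)$, which identifies the limit.

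The last claim follows from \eqref{e.expansion} and the continuity theorem for Laplace transforms.
\end{proof}

\begin{corollary}\label{c.uniform}
For every system, as $h\to0$ and uniformly in $x$,
\[
\dist(\kk(x,h),\Scal)\to0,\qquad\frac{\Lambda(x,h)\,p_{h^2}(x,x)}{P(\kk(x,h))}\to1 .
\]
For small $h$ we have $\mu(B(x,2h))\leqslant C\mu(B(x,h))$ and
\begin{equation}\label{e.upper}
N(h^{-2})\leqslant C\,\omega_h(M).
\end{equation}
\end{corollary}

\begin{proof}
The two limits hold along every contraction, by Proposition~\ref{p.charts} and Theorem~\ref{t.heat}. Along a contraction, $B(x_i,2h_i)$ lies in the image under $\Psi_i$ of a fixed compact set. By H\"ormander's condition for the limit fields, $B(x_i,h_i)$ contains the image of a fixed neighborhood of $o$. This gives the doubling bound. Finally, $N(h^{-2})\leqslant e\int p_{h^2}(x,x)\,d\mu$.
\end{proof}

\subsection{Points close to a Carnot group}

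Fix $\kappa\in(0,1/4)$ with $(1-\kappa)^{ns/2}>0.99$ and $(1+2\kappa)^{ns/2}<1.01$.

\begin{proposition}\label{p.good}
There are $\rho_0,r_0>0$ such that the following holds for every system and small $h$.

(1) Let $Y\subset Z_h(\rho_0)$ be measurable, and let $\Omega$ be an open set containing $B(x,r_0h)$ for all $x\in Y$. Then $\Omega$ has at least $0.99\,\omega_h(Y)$ Dirichlet eigenvalues in $[0,(1-\kappa)h^{-2}]$.

(2) Let $f\neq0$ vanish outside $Z_h(\rho_0)$ and satisfy $h^2\Ecal(f)\leqslant(1+\kappa)\|f\|^2$. Then $\omega_h\{f\neq0\}\geqslant1.05$.
\end{proposition}

\begin{proof}
(1) It is enough to show $\sigma^\Omega_{x,h}[0,1-\kappa]\geqslant0.99\,W(\kk(x,h))$ for $x\in Y$, and then to integrate against $d\mu/\Lambda$. Suppose this fails with $\rho_0=1/i$ and $r_0=i$ for every $i$. Then it fails along a contraction to some $\kk\in\Ccal$, which contradicts Theorem~\ref{t.heat} and \eqref{e.Weylconstant}.

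(2) By doubling, for any $r\geqslant1$ and small $h$ there is a partition $\sum\chi_\alpha^2=1$ by functions supported in balls of radius $rh$, with $h^2\sum|X\chi_\alpha|^2\leqslant C/r^2$. Fix $r$ with $C/r^2\leqslant\kappa$. The IMS formula
\[
\sum_\alpha\Ecal(\chi_\alpha f)=\Ecal(f)+\int\sum_\alpha|X\chi_\alpha|^2f^2d\mu
\]
shows that some $\chi_\alpha f\neq0$ has Rayleigh quotient at most $(1+2\kappa)h^{-2}$.

Suppose the claim fails for every $\rho_0$. We then obtain a contraction to some $\kk\in\Ccal$ and functions $f_i$ that are supported in $B(x_i,2rh_i)$, have Rayleigh quotient at most $(1+2\kappa)h_i^{-2}$, and satisfy $\omega_{h_i}\{f_i\neq0\}<1.05$. Pull them back to a fixed compact subset of $E$, normalize them in $L^2(\mu_i)$, and let $f$ be a weak limit. Jensen's inequality for the spectral measure of $f_i$, together with \eqref{e.heat}, gives
\[
\langle e^{-t\widehat L}f,f\rangle\geqslant e^{-(1+2\kappa)t},\qquad t>0 .
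\]
Letting $t\to0$ shows that $\|f\|=1$, so the convergence is strong. It also shows that $f$ has energy at most $1+2\kappa$. By Fatou's lemma along a subsequence converging almost everywhere, $W(\kk)\widehat\mu\{f\ne0\}\leqslant1.05$. Since $1.05\cdot1.01<1.0606$, this contradicts Proposition~\ref{p.FK}.
\end{proof}

\section{Dilations and the size of the Carnot region}\label{s.dilations}

Moving the base point conjugates $\kk(x,h)$, and changing the scale dilates it. We use these two actions to bring a definite share of $\omega_h$ close to $\Ccal$. The first step is a quantitative form of the Borel fixed point argument.

\begin{lemma}\label{l.orbit}
There is $a>0$ with the following property. For every $\kk\in\Scal$ and $0<\rho\leqslant1/2$ there are $|\xi|\leqslant\rho^{-a}$ and $t\in[\rho^a,\rho^{-a}]$ with
\begin{equation}\label{e.orbit}
\dist(\delta_t^{-1}e^{-\ad\xi}\kk,\Ccal)<\rho/2 .
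\end{equation}
If $n=2$, one can take $t=1$.
\end{lemma}

\begin{proof}
Choose a basis $\xi_1,\xi_2,\dots$ of $\ff$ such that each $\ff_j=\operatorname{span}(\xi_1,\dots,\xi_j)$ is an ideal. The curve $\tau\mapsto e^{\tau\ad\xi_j}\kk$ is polynomial in Pl\"ucker coordinates. So it has a limit in $\Scal$ as $\tau\to\infty$, and this limit is normalized by $\xi_j$. If $\kk$ is normalized by the ideal $\ff_{j-1}$, then so are its conjugates and their limits. By induction on $j$, the closure of the conjugacy class of $\kk$ contains an ideal $\kk'$.

For the same reason $\delta_t^{-1}\kk'$ converges as $t\to0$, and the limit lies in $\Ccal$. If $n=2$, then $\ff/\kk'$ is abelian, so $\kk'\supset[\ff,\ff]$ and already $\kk'\in\Ccal$.

Thus \eqref{e.orbit} can always be solved. Let $T(\rho)$ be the infimum of those $T$ for which it can be solved for every $\kk\in\Scal$ with $|\xi|,t,t^{-1}\leqslant T$, and with $t=1$ if $n=2$. By compactness of $\Scal$, $T(\rho)$ is finite. The function $T$ is monotone, and it is semialgebraic by the Tarski--Seidenberg theorem. Hence it grows at most like a power of $1/\rho$, see \cite[Chapter 2]{BCR}.
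\end{proof}

\begin{proposition}\label{p.abundance}
There is $A_0>0$ with the following property. For every system, $0<\rho\leqslant1/2$ and small $h$, there is $h'\in[\rho^{A_0}h,\rho^{-A_0}h]$ with
\[
\omega_{h'}(Z_{h'}(\rho))\geqslant\rho^{A_0}\,\omega_{h'}(M).
\]
If $n=2$, one can take $h'=h$.
\end{proposition}

\begin{proof}
The maps $\delta_t^{-1}e^{-\ad\xi}$ in Lemma~\ref{l.orbit} and their inverses have norms at most $\rho^{-C}$. So there is $b>0$ such that these maps send points of $\Gr$ at distance at most $2\rho^b$ to points at distance at most $\rho/4$.

By Corollary~\ref{c.uniform}, for small $h$ all the spaces $\kk(x,h)$ lie in a union of at most $\rho^{-C}$ balls of radius $2\rho^b$ with centers in $\Scal$. For one of these balls, with center $\kk$, the corresponding set $U\subset M$ satisfies $\omega_h(U)\geqslant\rho^C\omega_h(M)$.

Take $\xi$ and $t$ from Lemma~\ref{l.orbit} for this $\kk$. Put $h'=th$ and $\phi=\exp X^h_\xi$. The map $\phi$ is a diffeomorphism of $M$ with Jacobian $1+O(h)$. By Lemma~\ref{l.lifting}(1), for small $h$,
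\[
\phi(U)\subset Z_{h'}(\rho),\qquad\Lambda(\phi x,h')\leqslant\rho^{-C}\Lambda(x,h).
\]
Hence $\omega_{h'}(Z_{h'}(\rho))\geqslant\rho^C\omega_h(U)$. Finally, $\omega_{h'}(M)\leqslant\rho^{-C}\omega_h(M)$ by \eqref{e.scaling}.
\end{proof}

\section{Nodal deficiency}\label{s.deficiency}

In the elliptic case the difference $k-\nu_k$ can be expressed as a Morse index \cite{BKS}. In the same spirit, we bound it from below by adding test functions to those used by Courant. A nodal domain may enter the Carnot region while almost all of its mass lies elsewhere. We deal with such domains by exponential weights of Agmon type \cite{Ag}. The error is then exponentially small in a power of $1/\rho$, while the gain is polynomial in $\rho$.

\begin{theorem}\label{t.deficiency}
For every $A>0$ there are $\theta,\rho_1>0$ such that the following holds for every system, $0<\rho\leqslant\rho_1$ and small $h$. Suppose that
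\begin{equation}\label{e.share}
\omega_h(Z_h(\rho))\geqslant\rho^A\omega_h(M).
\end{equation}
Then the number $\nu$ of nodal domains of any eigenfunction with eigenvalue at most $h^{-2}$ satisfies
\[
\nu\leqslant N\big((1+\varepsilon)h^{-2}\big)-\frac{\rho^A}{50}\,\omega_h(M),\qquad\varepsilon=\exp(-\rho^{-\theta}).
\]
\end{theorem}

\begin{proof}
We measure lengths in units of $h$. That is, we replace $X_j$, $d$ and $\Ecal$ by $hX_j$, $d/h$ and $h^2\Ecal$. For $U\subset M$ write $U_r=\{x:d(x,U)<r\}$. Put $Z=Z_h(\rho)$ and $q(f,g)=\Ecal(f,g)-\langle f,g\rangle$.

\emph{Step 1: choice of a region.} The map $e^{-\ad\xi}$ fixes each point of $\Ccal$ and has Lipschitz constant at most $C(1+|\xi|)^C$ on $\Gr$. By Lemma~\ref{l.lifting}(1) and (3), there is $\theta>0$ such that, with $\ell=\rho^{-2\theta}$,
\[
\{x:d(x,Z)<\ell^2\}\subset Z_h(\rho_0)
\]
for all sufficiently small $\rho$ and small $h$.

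Consider the sets $\{d(\cdot,Z)<4j\ell\}$ for $1\leqslant j\leqslant\ell/4$. If their $\omega_h$-measure grew by a factor greater than $1.01$ at each step, then \eqref{e.share} would give $1.01^{\ell/4-2}\rho^A\leqslant1$. This is false for small $\rho$. So one of these sets, which we call $Y$, satisfies
\begin{equation}\label{e.Y}
Y_{4\ell}\subset Z_h(\rho_0),\qquad\omega_h(Y_{4\ell})\leqslant1.01\,\omega_h(Y),\qquad\omega_h(Y)\geqslant\rho^A\omega_h(M).
\end{equation}
Put $\eta=e^{-\kappa\ell/2}$. We take $\rho$ so small that $\ell\geqslant\max(1,r_0)$ and $10\eta\leqslant\kappa$.

\emph{Step 2: counting visible domains.} Let $u_1,\dots,u_\nu$ be the restrictions of the eigenfunction to its nodal domains, normalized in $L^2$. Let $V$ be their span. Then $q\leqslant0$ on $V$. Call $u_i$ \emph{visible} if $\int_{Y_{2\ell}}u_i^2\,d\mu\geqslant\eta^2$. The function
\[
\chi=\big(e^{-\kappa(d(\cdot,Y)-2\ell)_+}-\eta^2\big)_+
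\]
vanishes outside $Y_{3\ell}$, is at least $1/2$ on $Y_{2\ell}$, and satisfies $|X\chi|\leqslant\kappa(\chi+\eta^2)$. If $u_i$ is visible, then $\|\chi u_i\|^2\geqslant\eta^2/4\geqslant\eta^4$. So \eqref{e.nodal} gives
\[
\Ecal(\chi u_i)\leqslant\|\chi u_i\|^2+2\kappa^2\big(\|\chi u_i\|^2+\eta^4\big)\leqslant(1+\kappa)\|\chi u_i\|^2 .
\]
The sets $\{\chi u_i\neq0\}$ are disjoint. By Proposition~\ref{p.good}(2) and \eqref{e.Y}, the number of visible $u_i$ is at most
\[
\frac{1.01}{1.05}\,\omega_h(Y)<0.97\,\omega_h(Y).
\]

\emph{Step 3: additional test functions.} Consider the span of the Dirichlet eigenfunctions of $Y_\ell$ with eigenvalue at most $1-\kappa$. By Proposition~\ref{p.good}(1) its dimension is at least $0.99\,\omega_h(Y)$. Let $V'$ be its subspace on which $q(f,u_i)=0$ for all visible $u_i$. Then
\[
\dim V'\geqslant\omega_h(Y)/50,\qquad q(f,f)\leqslant-\kappa\|f\|^2\quad\text{for }f\in V'.
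\]

Suppose $u_i$ is not visible. Apply \eqref{e.nodal} with a $1$-Lipschitz cutoff that equals one on $Y_\ell$ and vanishes outside $Y_{2\ell}$. This gives
\[
\int_{Y_\ell}\big(|Xu_i|^2+u_i^2\big)d\mu\leqslant3\eta^2 .
\]
The nodal domains are disjoint, and $\Ecal(f)+\|f\|^2\leqslant2\|f\|^2$ on $V'$. By the Cauchy--Schwarz inequality,
\[
|q(f,w)|\leqslant\sqrt6\,\eta\,\|f\|\,\|w\|,\qquad f\in V',\ w\in V.
\]
Using $\|w\|\leqslant\|f\|+\|f+w\|$ we obtain
\[
q(f+w,f+w)\leqslant-\frac\kappa2\|f\|^2+5\eta\|f\|\,\|f+w\|\leqslant\frac{13\eta^2}{\kappa}\|f+w\|^2 .
\]
The first inequality shows that $V\cap V'=\{0\}$. For small $\rho$ we have $13\eta^2/\kappa\leqslant\varepsilon$. The min-max principle now gives $N((1+\varepsilon)h^{-2})\geqslant\nu+\dim V'$.
\end{proof}

\section{Pleijel's theorem}\label{s.main}

We can now state the main result.

\begin{theorem}\label{t.main}
For all $m$ and $s$ there is $\gamma(m,s)<1$ with the following property. Suppose that $(M,\mu,X)$ satisfies Assumption~\ref{a.system}, and that it is analytic or $n=2$. Then
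\[
\limsup_{k\to\infty}\frac{\nu_k}{k}\leqslant\gamma(m,s).
\]
\end{theorem}

In order to apply Theorem~\ref{t.deficiency} we need \eqref{e.share} at every small scale, and we need to know that eigenvalues do not cluster.

\begin{proposition}\label{p.tame}
There are $A,C,\alpha>0$ such that, for every system as in Theorem~\ref{t.main}, all $\rho,\varepsilon\in(0,1/2]$ and small $h$, inequality \eqref{e.share} holds and
\begin{equation}\label{e.cluster}
N\big((1+\varepsilon)h^{-2}\big)-N\big((1-\varepsilon)h^{-2}\big)\leqslant C\varepsilon^\alpha\omega_h(M).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take $A,C,\alpha$ from Proposition~\ref{p.tame}, and then $\theta,\rho_1$ from Theorem~\ref{t.deficiency}. Fix $\rho\leqslant\min(\rho_1,1/2)$ so small that $\varepsilon=\exp(-\rho^{-\theta})$ satisfies $C\varepsilon^\alpha\leqslant\rho^A/100$. For large $k$ put $h=\lambda_k^{-1/2}$. Then $N((1-\varepsilon)h^{-2})\leqslant k\leqslant N(h^{-2})$. By Theorem~\ref{t.deficiency}, \eqref{e.cluster} and \eqref{e.upper},
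\[
\nu_k\leqslant k-\frac{\rho^A}{100}\,\omega_h(M)\leqslant(1-c\rho^A)\,k .
\]
The constant depends only on $n,m,s$, and $n\leqslant\dim\ff$ is bounded in terms of $m$ and $s$.
\end{proof}

\subsection{Analytic systems}

We use two results from o-minimal geometry. By \cite{CLR}, if a globally subanalytic function is integrable in some of its variables, then the integral is a polynomial in globally subanalytic functions of the other variables and their logarithms. In particular it is definable in the structure $\R_{\mathrm{an},\exp}$. By \cite{DM} this structure is o-minimal, so a bounded definable function of $h$ has a limit as $h\to0$.

\begin{proof}[Proof of Proposition~\ref{p.tame} for analytic systems]
For $f\in C(\Gr)$ put
\[
I_f(h)=\int_M\frac{f(\kk(x,h))}{\Lambda(x,h)}\,d\mu(x).
\]
Split $M$ into finitely many semianalytic pieces, each relatively compact in an analytic chart. In such a chart $d\mu/\Lambda=\det(\beta\beta^*)^{-1/2}dx$, where $\beta=\beta_{x,h}$. The projection onto $\kk(x,h)$ is $\mathrm{Id}-\beta^*(\beta\beta^*)^{-1}\beta$. So if $f$ is a polynomial, the integrand is globally subanalytic in $(x,h)$, and $I_f/I_1$ has a limit as $h\to0$. By uniform approximation the same holds for every $f\in C(\Gr)$.

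Choose a continuous $f$ with values in $[0,1]$ that equals one where $\dist(\cdot,\Ccal)\leqslant\rho/2$ and vanishes where $\dist(\cdot,\Ccal)\geqslant\rho$. The ratio $I_{fW}/I_W$ has a limit as $h\to0$. By Proposition~\ref{p.abundance} this limit is at least $(\rho/2)^{A_0}$. Hence \eqref{e.share} holds for all small $h$, with $A=2A_0+1$.

In the same way $I_1(th)/I_1(h)$ has a limit for each $t>0$. By \eqref{e.scaling}, $I_1$ is therefore regularly varying at zero, with an index $-2a$ such that $n\leqslant2a\leqslant ns$. By Corollary~\ref{c.uniform}, $\operatorname{Tr}e^{-h^2L}\sim I_P(h)$, which is asymptotic to a positive multiple of $I_1(h)$. Karamata's Tauberian theorem \cite[Theorem 1.7.1]{BGT} shows that $N(t\lambda)/N(\lambda)\to t^a$ as $\lambda\to\infty$. With \eqref{e.upper} this gives \eqref{e.cluster} for $\alpha=1$.
\end{proof}

\subsection{Surfaces}

We use spectral averaging \cite[Section 4]{CH}: if $S$ is self-adjoint, $V\geqslant0$ is bounded and $I$ is an interval, then
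\begin{equation}\label{e.averaging}
\int_0^\infty\|1_I(S+\tau V)V^{1/2}f\|^2d\tau\leqslant|I|\,\|f\|^2 .
\end{equation}
For $S=-\partial_x^2$ and compactly supported $f$ this extends to polynomials $V\geqslant0$. Indeed, one applies it to $\min(V,j)$ and open intervals, and uses strong resolvent convergence and Fatou's lemma as $j\to\infty$.

\begin{lemma}\label{l.surface}
Let $n=2$. There are $C,\alpha>0$ such that $\sigma^\kk(I)\leqslant C|I|^\alpha$ for all $\kk\in\Scal$ and all intervals $I\subset[0,2]$.
\end{lemma}

\begin{proof}
There is an ideal $\mathfrak n$ of codimension one in $\ff$ that contains $\kk$ as an ideal. An orthogonal change of the generators does not alter $\widehat L$, so we may assume $e_2,\dots,e_m\in\mathfrak n$. Take $\eta\in\mathfrak n\setminus\kk$, and use the coordinates $(x,y)\mapsto\exp(\kk)\exp(y\eta)\exp(xe_1)$ on $E$. Then $\widehat X_{e_1}=\partial_x$ and $\widehat X_{e_j}=b_j(x)\partial_y$ for $j\geqslant2$, where the $b_j$ are polynomials of degree less than $s$. Thus
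\[
\widehat L=-\partial_x^2-V(x)\partial_y^2,\qquad V=\sum_jb_j^2\not\equiv0 .
\]
Rescale $y$ so that $\max_{[-1,1]}V=1$. The resulting operators form a compact family.

Since $P$ is bounded, it suffices to estimate $\sigma^\kk(I)/p_1^\kk(o,o)$. This ratio does not depend on the normalization of the invariant measure, so we use $dx\,dy$. Put
\[
S_\tau=-\partial_x^2+\tau V,\qquad \pi(\tau)=e^{-S_\tau}(0,0),\qquad\sigma_\tau(I)=1_I(S_\tau)(0,0).
\]
After a Fourier transform in $y$, the ratio equals $\int\sigma_{\zeta^2}(I)\,d\zeta\big/\int\pi(\zeta^2)\,d\zeta$. By the Feynman--Kac formula $\pi(\tau)\leqslant1$, and $\pi(\tau)\geqslant c$ for $\tau\leqslant1$. So the denominator is at least $c$. We also have
\begin{equation}\label{e.tails}
\sigma_\tau(I)\leqslant e^2\pi(\tau),\qquad\int\zeta^2\pi(\zeta^2)\,d\zeta\leqslant C .
\end{equation}
The second bound holds because the integral is a multiple of a second derivative of the heat kernel, and H\"ormander's estimates are uniform over the family.

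Let $0<\delta\leqslant1$. By equivalence of norms on polynomials of bounded degree, there is an interval $J\subset[0,\delta]$ of length $c\delta$ on which $V\geqslant c\delta^{2s}$. Put $g=1_J/|J|$. Every $\varphi$ in the range of $1_I(S_\tau)$ satisfies $\|\varphi'\|^2\leqslant2\|\varphi\|^2$, so $|\varphi(0)-\langle\varphi,g\rangle|^2\leqslant2\delta\|\varphi\|^2$. Hence, using \eqref{e.averaging} for the second inequality,
\[
\sigma_\tau(I)\leqslant4\delta+2\|1_I(S_\tau)g\|^2,\qquad\int_0^\infty\|1_I(S_\tau)g\|^2d\tau\leqslant C|I|\delta^{-2s-1}.
\]
We use these bounds for $\delta\leqslant|\zeta|\leqslant\delta^{-1/2}$, and \eqref{e.tails} for the other $\zeta$. This gives
\[
\int\sigma_{\zeta^2}(I)\,d\zeta\leqslant C\big(\delta^{1/2}+|I|\delta^{-2s-2}\big).
\]
It remains to take $\delta^{2s+3}=|I|/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.tame} for $n=2$]
Inequality \eqref{e.share} is Proposition~\ref{p.abundance} with $h'=h$. By Theorem~\ref{t.heat} and Lemma~\ref{l.surface}, we have $\sigma^M_{x,h}[1-\varepsilon,1+\varepsilon]\leqslant C\varepsilon^\alpha$ for all $x$ and small $h$. Integrating against $d\mu/\Lambda$ gives \eqref{e.cluster}.
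\end{proof}

\subsection{General smooth systems}

\begin{theorem}\label{t.smooth}
There is $c=c(m,s)>0$ such that, for every system, the set $\{k:\nu_k\leqslant(1-c)k\}$ has lower density at least $c$.
\end{theorem}

\begin{proof}
Fix a sufficiently small $\rho$, depending only on $n,m,s$. For small $h$ take $h'$ from Proposition~\ref{p.abundance}. Dilations fix the points of $\Ccal$. So, by \eqref{e.scaling}, condition \eqref{e.share} holds at all scales in $[h'/2,h']$, with $C\rho$ in place of $\rho$ and with $A=2A_0$. Let $\varepsilon$ be the corresponding number in Theorem~\ref{t.deficiency}, and put $\omega=\omega_{h'}(M)$.

By \eqref{e.upper} we have $N(4/h'^2)\leqslant C\omega$. Hence one of the numbers $\lambda=(1+\varepsilon)^j/h'^2$ in $[1/h'^2,2/h'^2]$ satisfies $N((1+\varepsilon)\lambda)-N(\lambda)\leqslant C\varepsilon\omega$. Since $\varepsilon$ is much smaller than $\rho^A$, Theorem~\ref{t.deficiency} gives $c_1>0$ such that
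\[
\nu_k\leqslant N(\lambda)-3c_1\omega\qquad\text{for all }k\leqslant N(\lambda).
\]
In particular $N(\lambda)>3c_1\omega$. For $N(\lambda)-c_1\omega\leqslant k\leqslant N(\lambda)$ we get $\nu_k\leqslant k-2c_1\omega\leqslant(1-c)k$.

Thus at least $c_1\omega$ integers $k\leqslant C\omega$ have the required property. The number $\omega$ is comparable to $\omega_h(M)$, which is continuous in $h$ and tends to infinity as $h\to0$. The claim follows.
\end{proof}

\begin{remark}
We do not know whether \eqref{e.main} holds for all smooth systems with $n\geqslant3$. Analyticity was used only in Proposition~\ref{p.tame}.
\end{remark}

\section{Dependence on the step}\label{s.example}

On Riemannian manifolds the constant in \eqref{e.Pleijel} can be chosen to depend only on the dimension. This fails for singular structures.

\begin{proposition}
For even $p$ consider $X_1=\partial_x$ and $X_2=(2\sin(x/2))^p\partial_y$ on the torus $(\R/2\pi\mathbb Z)^2$ with Lebesgue measure. This system is analytic and has step $p+1$. If $p$ is large, then
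\[
\limsup_{k\to\infty}\frac{\nu_k}{k}\geqslant\frac{1}{1+8\cdot1.1^{1-p}} .
\]
\end{proposition}

\begin{proof}
The operator $L$ is the direct sum of the operators $S_l=-\partial_x^2+l^2(2\sin(x/2))^{2p}$, $l\in\mathbb Z$. For large $j$ put $b=j^{-1/(p+1)}$, and let $\varphi>0$ be the ground state of $S_j$, with eigenvalue $\lambda$. Testing with $\cos(\pi x/2b)$ on $[-b,b]$ gives $\lambda\leqslant4b^{-2}$. The eigenfunction $\varphi(x)\cos jy$ has $2j$ nodal domains.

Let $n_l$ be the number of eigenvalues of $S_l$ in $[0,\lambda]$. Then $n_l=0$ for $|l|>j$, and $n_0=o(j)$.

Let $1.1^{-p}j\leqslant|l|\leqslant j$. For $1.3b\leqslant|x|\leqslant\pi$ the potential is at least $(12/11)^{2p}b^{-2}$. Compare with a square well of this depth on $[-2b,2b]$ with Neumann conditions. As $p\to\infty$, its second eigenvalue times $b^2$ tends to $(\pi/1.3)^2>4$. So $n_l\leqslant1$ when $p$ is large.

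Let $0<|l|<1.1^{-p}j$. The potential exceeds $\lambda$ for $\pi b(j/|l|)^{1/p}\leqslant|x|\leqslant\pi$. Neumann bracketing gives $n_l\leqslant1+4(j/|l|)^{1/p}$.

Summing over $l$, we obtain $N(\lambda)\leqslant2j\,(1+8\cdot1.1^{1-p}+o(1))$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{l.convolution}}\label{s.appendix}

\emph{Dimension three.} The group is $\R^3$ or the Heisenberg group. In both cases the product on $\R^2\times\R$ has the form $(z+z',t+t'+c(z,z'))$. We have
\[
\Acal(f)^{1/2}=\sup_{K\geqslant0,\ \|K\|_2=1}\iint f(y)K(g)f(yg)\,dy\,dg .
\]
For fixed $z,z'$ apply the one-dimensional Riesz rearrangement inequality \cite[Chapter 3]{LL} in $t,t'$. This removes the shift $c(z,z')$. Then apply the same inequality in $\R^3$. After scaling, we may assume that the group is $\R^3$, that $f$ and $K$ are radial, and that $\{f\ne0\}$ is the unit ball.

Write $f(x)=\varphi(|x|)/(\sqrt{4\pi}|x|)$ and $K(x)=g(|x|)/(\sqrt{4\pi}|x|)$, which preserves $L^2$ norms. The double integral equals
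\[
\sqrt\pi\int_0^1\!\!\int_0^1\varphi(r)\varphi(r')\,Tg(r,r')\,dr\,dr',\qquad Tg(r,r')=\int_{|r-r'|}^{r+r'}g(t)\,dt .
\]
So $\Acal(f)\leqslant\pi\|T^*T\|\,\|f\|_2^4$, where $T:L^2(0,2)\to L^2((0,1)^2)$.

For $t\leqslant t'$ the kernel of $T^*T$ is the area of $\{|r-r'|<t,\ r+r'>t'\}$. With $u=2-t'$, this area is $u^2/2$ if $u\leqslant t$, and $t(u-t/2)$ if $t\leqslant u$. Hence
\[
\|T^*T\|_{HS}^2=2\int_0^1\frac{u^4}{4}(2-2u)\,du+2\int_0^1\!\!\int_t^{2-t}t^2\Big(u-\frac t2\Big)^2du\,dt=\frac1{30}+\frac{17}{90}=\frac29 .
\]
Therefore $\Acal(f)\leqslant\frac{\pi\sqrt2}{3}\|f\|_2^4=c_3\,\frac{4\pi}{3}\,\|f\|_2^4$.

\emph{Induction.} We use the slicing argument of Klein and Russo \cite{KR}. Write the group as $G'\rtimes\{g_t:t\in\R\}$, where $G'$ is simply connected and nilpotent of dimension $n-1$. Conjugation by $g_t$ preserves the Haar measure of $G'$. Put $f_t(y)=f(yg_t)$ and $\check f(y)=f(y^{-1})$. Since $G'$ is unimodular, $\|f_t*\check f_t\|_2=\|\check f_t*f_t\|_2$, and so
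\[
\|\check f_t*f_{t'}\|_2^2=\langle f_t*\check f_t,\,f_{t'}*\check f_{t'}\rangle\leqslant\Acal(f_t)^{1/2}\Acal(f_{t'})^{1/2}.
\]
Let $a(t)=\Acal(f_t)^{1/4}$. Minkowski's inequality and the sharp Young inequality on $\R$ \cite{Be} give
\[
\Acal(f)\leqslant\|\check a*a\|_2^2\leqslant\frac{4}{3\sqrt3}\,\|a\|_{4/3}^4 .
\]
By induction $a(t)^4\leqslant c_{n-1}v(t)\|f_t\|_2^4$, where $v(t)=|\{f_t\neq0\}|$. H\"older's inequality now gives
\[
\|a\|_{4/3}^4\leqslant c_{n-1}\int v\,dt\,\Big(\int\|f_t\|_2^2\,dt\Big)^2=c_{n-1}\,|\{f\neq0\}|\,\|f\|_2^4 .
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.

\bibitem{AMY} I.~Androulidakis, O.~Mohsen, R.~Yuncken, \emph{A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture}, arXiv:2201.12060.

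\bibitem{Be} W.~Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. 102 (1975).

\bibitem{BM} P.~B\'erard, D.~Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{BKS} G.~Berkolaiko, P.~Kuchment, U.~Smilansky, \emph{Critical partitions and nodal deficiency of billiard eigenfunctions}, Geom. Funct. Anal. 22 (2012).

\bibitem{BGT} N.~H.~Bingham, C.~M.~Goldie, J.~L.~Teugels, \emph{Regular variation}, Cambridge Univ. Press, 1987.

\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{CGT} M.~Carfagnini, M.~Gordina, A.~Teplyaev, \emph{Dirichlet metric measure spaces: spectrum, irreducibility, and small deviations}, arXiv preprint, 2024.

\bibitem{CKL} W.-C.~Chen, W.-T.~Kao, C.-K.~Lien, \emph{The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632; \emph{The isoperimetric inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905.

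\bibitem{Ch} M.~Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991).

\bibitem{CHT1} Y.~Colin de Verdi\`ere, L.~Hillairet, E.~Tr\'elat, \emph{Small-time asymptotics of hypoelliptic heat kernels near the diagonal, nilpotentization and related results}, Ann. H. Lebesgue 4 (2021).

\bibitem{CHT2} Y.~Colin de Verdi\`ere, L.~Hillairet, E.~Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians}, arXiv:2212.02920.

\bibitem{CH} J.-M.~Combes, P.~D.~Hislop, \emph{Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. 124 (1994).

\bibitem{CLR} G.~Comte, J.-M.~Lion, J.-P.~Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).

\bibitem{DM} L.~van den Dries, C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

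\bibitem{EL} S.~Eswarathasan, C.~Letrouit, \emph{Nodal sets of eigenfunctions of sub-Laplacians}, arXiv:2301.11075.

\bibitem{FP} C.~Fefferman, D.~H.~Phong, \emph{Subelliptic eigenvalue problems}, Conference on harmonic analysis in honor of Antoni Zygmund, Wadsworth, 1983.

\bibitem{FS} G.~B.~Folland, E.~M.~Stein, \emph{Hardy spaces on homogeneous groups}, Princeton Univ. Press, 1982.

\bibitem{FH1} R.~L.~Frank, B.~Helffer, \emph{On Courant and Pleijel theorems for sub-Riemannian Laplacians}, arXiv:2402.13953.

\bibitem{FH2} R.~L.~Frank, B.~Helffer, \emph{Pleijel's theorem for a class of degenerate elliptic operators}, arXiv:2606.04951.

\bibitem{Ho} L.~H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem{KR} A.~Klein, B.~Russo, \emph{Sharp inequalities for Weyl operators and Heisenberg groups}, Math. Ann. 235 (1978).

\bibitem{LY} P.~Li, S.-T.~Yau, \emph{On the Schr\"odinger equation and the eigenvalue problem}, Comm. Math. Phys. 88 (1983).

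\bibitem{LL} E.~H.~Lieb, M.~Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.

\bibitem{Mo} O.~Mohsen, \emph{Tangent groupoid and tangent cones in sub-Riemannian geometry}, arXiv preprint, 2022.

\bibitem{NSW} A.~Nagel, E.~M.~Stein, S.~Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).

\bibitem{Pl} \AA.~Pleijel, \emph{Remarks on Courant's nodal line theorem}, Comm. Pure Appl. Math. 9 (1956).

\bibitem{Qiu} Y.~Qiu, \emph{A note on the Pleijel theorem for $H$-type groups}, arXiv:2510.19381.

\bibitem{RS} L.~P.~Rothschild, E.~M.~Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem{Yo} J.~A.~Yorke, \emph{Periods of periodic solutions and the Lipschitz constant}, Proc. Amer. Math. Soc. 22 (1969).

\end{thebibliography}

\end{document}
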